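\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\rec}{rec}

\begin{document}

\title[Ancient solutions of the inverse mean curvature flow]{Convex ancient solutions of the inverse mean curvature flow in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all complete convex ancient solutions of the inverse mean curvature flow in $\R^{n+1}$, $n\ge2$, closed or not. They correspond bijectively to pairs $(P,\f)$, where $P$ is a closed convex set of codimension at least two, out of which the solution emerges, and $\f$ is a positive concave function on $P$ with infinite slope at the boundary. In particular, the closed solutions form an infinite dimensional family. We also prove that a complete convex solution is determined by its initial hypersurface, and we classify the convex self-expanders and the convex ancient solutions in the sphere.
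\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the inverse mean curvature flow
\begin{equation}\label{flow}
\dot x=H^{-1}\nu
\end{equation}
of complete convex hypersurfaces $M_t=\partial K_t$ in $\R^{n+1}$, $n\ge2$. A solution is called \emph{ancient} if it exists on an interval $(-\infty,T)$.

Forward in time the flow is well understood. Gerhardt \cite{G90} and Urbas \cite{U90} proved that closed, star-shaped, mean convex hypersurfaces expand forever and become round. Non-compact convex solutions were constructed by Daskalopoulos and Huisken \cite{DH} for a class of entire graphs, and by Choi and Daskalopoulos \cite{CD} in general. Choi and Hung \cite{CH} treated convex initial data with singularities and showed that these may persist for some time.

Much less is known backward in time. For contracting flows the classification of convex ancient solutions is a central problem, see e.g.\ \cite{DHS,ADS}. For expanding flows Risa and Sinestrari \cite{RS} proved that a closed ancient solution \emph{which comes out of a point} is a family of spheres. Non-compact examples are given by the rotationally symmetric self-expanders in \cite{DH,DLW}, and Drugan, Fong and Lee \cite{DFL} proved rotational symmetry for self-expanders with cylindrical ends. This leaves the problem of finding all convex ancient solutions. To our knowledge it was not even known whether there is a smooth closed one other than the sphere.

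We solve this problem in every dimension, without assumptions on symmetry, curvature or behaviour at infinity. Let $P\subset\R^{n+1}$ be a non-empty closed convex set of dimension $j\le n-1$, and put $k=n-j\ge1$. We use Euclidean coordinates
\[
x=(z,y)\in\R^j\times\R^{k+1}
\]
in which $\{y=0\}$ is the affine hull of $P$. The interior and the boundary of $P$ in $\R^j$ are denoted by $\ri P$ and $\partial P$. If $\f:\ri P\to(0,\infty)$ is concave, we call $(P,\f)$ a \emph{datum}.

\begin{thm}\label{T1}
Let $M_t=\partial K_t$ be a smooth, complete, convex ancient solution of \eqref{flow}. Then $P=\bigcap_tK_t$ is non-empty and $j=\dim P\le n-1$. The sets $K_t$ are invariant under the action of $O(k+1)$ on $y$, and the radii $u(t,z)$ of their slices $\{z=\mathrm{const}\}$ satisfy
\begin{equation}\label{lim}
\lim_{t\to-\infty}e^{-t/k}u(t,z)=\f(z)
\end{equation}
locally uniformly in $\ri P$, where $(P,\f)$ is a datum such that
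\begin{equation}\label{slope}
\lim_{z\to z_1}\frac{\f(z)}{\dist(z,\partial P)}=\infty\qquad\forall\,z_1\in\partial P.
\end{equation}
Conversely, every datum satisfying \eqref{slope} belongs to exactly one maximal smooth, complete, convex ancient solution. Its leaves are closed if and only if $P$ is compact, and then it exists for all $t\in\R$.
\end{thm}

Spheres correspond to $j=0$, and round cylinders to affine subspaces $P$. In $\R^3$ every other solution is a surface of revolution, described by an interval and a concave function on it. Data violating \eqref{slope} belong to solutions with singularities on $\partial P$; these are classified as well.

The proof needs a uniqueness theorem for the initial value problem. For non-compact leaves we have not found it in the literature.

\begin{thm}\label{T2}
Let $K_0\subset\R^{n+1}$ be closed and convex with non-empty interior. Any two smooth, complete, convex solutions of \eqref{flow} which converge locally to $\partial K_0$ as $t\downarrow0$ coincide as long as both exist.
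\end{thm}

\begin{cor}\label{C1}
The complete convex self-expanders, $H^{-1}=c\,x\cdot\nu$ with $c>0$, correspond bijectively to the data satisfying \eqref{slope} for which $P$ is a cone with vertex $0$ and $\f$ is homogeneous of some degree $d\in[0,1)$. Here $c^{-1}=k(1-d)$. For $n=2$ all of them are surfaces of revolution, while for each $n\ge3$ some are not.
\end{cor}

\begin{cor}\label{C2}
The maximal smooth, closed, convex ancient solutions of the inverse mean curvature flow in $\Ss^n\subset\R^{n+1}$ correspond bijectively to the data for which $P\ne\{0\}$ is a cone with vertex $0$, $\f$ is homogeneous of degree $1$, and the limit in \eqref{slope} holds for all $z_1\in\partial P\setminus\{0\}$.
\end{cor}

Our starting point is an idea in Gerhardt's study of non-scale-invariant flows \cite[Lemma 3.5]{G14}. The Aleksandrov reflection of Chow and Gulliver \cite{CG} bounds the oscillation of an expanding solution in terms of the initial hypersurface alone, however far the solution expands. Comparison with explicit solutions then determines the correct scale, and the curvatures are estimated afterwards by the maximum principle.

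We let the initial time tend to $-\infty$. The oscillation estimate then restricts the dimension of $P$ and bounds the rescaled radii, and reflection gives the symmetry, as in \cite{RS} for a point. The explicit solutions are round cones instead of spheres, and only the variable $y$ is rescaled. For non-compact leaves we also show that the behaviour at spatial infinity cannot influence the solution.

The approximation from inside in Section \ref{S2} is taken from \cite{CD,CH}. Lemma \ref{L:curv} contains versions of estimates in \cite{CD} and \cite{HI}, for which we include short proofs.

\section{Definitions and conventions}\label{S2}
A \emph{convex domain} is a closed convex subset of $\R^{n+1}$ with non-empty interior; the whole space is allowed. An \emph{oval} is a compact convex domain whose boundary is smooth with positive principal curvatures. We write $\rec K$ for the recession cone of $K$, $|\partial K|$ for the surface area of a compact convex set, and $\jx=(1+|x|^2)^{1/2}$. Convergence of closed convex sets is meant in the local Hausdorff sense. For the elementary facts from convex geometry see \cite{S}.

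A \emph{convex solution} is a continuous family of convex domains $K_t\ne\R^{n+1}$ whose boundaries are smooth in space and time, have $H>0$, and move outward with normal velocity
\[
q=H^{-1}.
\]
These are the solutions in Theorems \ref{T1} and \ref{T2}. Let $\LL=\frac d{dt}-q^2\Delta$, where $\Delta$ is the Laplacian of $M_t$. The standard evolution equations are
\begin{equation}\label{evol}
\LL\log q=q^2|A|^2+q^2|\nabla\log q|^2,\qquad
\LL\eta=2q\,D\eta\cdot\nu-q^2\tr_{TM}D^2\eta
\end{equation}
for a function $\eta$ in $\R^{n+1}$, and convexity implies $\frac1n\le q^2|A|^2\le1$.

An oval $X$ is the initial value of a unique solution $X_t$, $0\le t<\infty$, and every $X_t$ is an oval \cite{G90,U90,U91}. There holds $|\partial X_t|=e^t|\partial X|$.

If $X$ lies in the interior of $K_s$ for a convex solution $K_t$, then $X_{t-s}$ stays in the interior of $K_t$, because the distance of the boundaries is attained and does not decrease. This \emph{avoidance principle} remains true if $\partial K_t$ has singular points at which it cannot be touched by a ball from inside.

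For a convex domain $K$ and $t\ge0$ define
\begin{equation}
\Phi_tK=\overline{\textstyle\bigcup\{X_t: X\text{ is an oval in the interior of }K\}}.
\end{equation}
The union is directed, so $\Phi_tK$ is a convex domain containing $K$. The following properties are immediate from the definition and the avoidance principle.
\begin{enumerate}
\item $\Phi_t$ is a semigroup. It preserves inclusions and commutes with rigid motions and dilations. A ball of radius $r$ is mapped to the concentric ball of radius $e^{t/n}r$.
\item If $K$ is the closure of an increasing union of convex domains $K^i$, then $\Phi_tK$ is the closure of $\bigcup\Phi_tK^i$.
\item $\Phi_t$ is continuous on compact convex domains, and $|\partial\Phi_tK|=e^t|\partial K|$ for compact $K$.
\end{enumerate}
For (3), note that a domain close to $K$ lies between $(1-\e)K$ and $(1+\e)K$, if the origin is an interior point of $K$.

\begin{defn}
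An \emph{ancient orbit} is a family of convex domains $K_t$, $t\in\R$, not all equal to $\R^{n+1}$, such that $K_t=\Phi_{t-s}K_s$ for $s<t$. We put
\[
P=\bigcap_tK_t,\qquad T=\sup\{t:K_t\ne\R^{n+1}\}.
\]
\end{defn}

\section{First estimates}
We begin with the reflection principle of \cite{CG}.

\begin{lem}\label{L:refl}
Let $|e|=1$, let $K\subset\{x\cdot e\le\lambda\}$ be a convex domain, and let $\sigma$ be the reflection in $\{x\cdot e=\lambda\}$. Then
\begin{equation}\label{refl}
\sigma\bigl(\Phi_tK\cap\{x\cdot e\ge\lambda\}\bigr)\subset\Phi_tK\qquad\forall\,t\ge0.
\end{equation}
\end{lem}
\begin{proof}
We may assume that $K$ is an oval and $\lambda=0$. The support function $h$ solves the parabolic equation $\partial_th=(\sum_ir_i^{-1})^{-1}$ on $\Ss^n$, where the $r_i$ are the eigenvalues of $\nabla^2h+h\,g_{\Ss^n}$. The function $h\circ\sigma$ solves the same equation. On the hemisphere $\{\xi\cdot e\ge0\}$ we have $h\le h\circ\sigma$ initially, and equality always holds on the equator. Hence the inequality is preserved.

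Let $x\in\Phi_tK$ with $x\cdot e\ge0$. If $\xi\cdot e\ge0$, then $\sigma x\cdot\xi\le x\cdot\xi\le h(\xi)$. If $\xi\cdot e\le0$, then $\sigma x\cdot\xi\le h(\sigma\xi)\le h(\xi)$. Thus $\sigma x\in\Phi_tK$.
\end{proof}

This yields the oscillation estimate.

\begin{cor}\label{C:osc}
Let $K\subset\bar B_R(0)$ be a convex domain and $\rho>0$. Then
\begin{equation}
e^t|\partial K|>|\Ss^n|(\rho+2R)^n\quad\Longrightarrow\quad B_\rho(0)\subset\Phi_tK.
\end{equation}
\end{cor}
\begin{proof}
Surface area is monotone on convex sets, so $\Phi_tK$ contains a point $x$ with $|x|>\rho+2R$. If $|x'|<\rho$, the hyperplane bisecting $x$ and $x'$ has distance
\[
\frac{|x|^2-|x'|^2}{2|x-x'|}\ge\frac{|x|-|x'|}2>R
\]
from the origin. Now apply \eqref{refl}.
\end{proof}

Next we describe the barriers. Split $\R^{n+1}=\R^j\times\R^{k+1}$ with $k\ge1$, and let $\ell$ be an affine function on $\R^j$ which is positive somewhere. As long as $e^{t/k}|D\ell|<1$ we define
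\begin{equation}
C_t(\ell)=\Bigl\{(z,y):\ |y|\le\frac{e^{t/k}\ell(z)}{\sqrt{1-e^{2t/k}|D\ell|^2}}\Bigr\}.
\end{equation}

\begin{lem}\label{L:cone}
If $K\subset\{|y|\le e^{s/k}\ell(z)\}$, then $\Phi_{t-s}K\subset C_t(\ell)$ for all $t\ge s$ with $e^{t/k}|D\ell|<1$.
\end{lem}
\begin{proof}
For constant $\ell$ the sets $C_t(\ell)$ are expanding cylinders. Otherwise $C_t(\ell)$ is the product of $\R^{j-1}$ and a round cone, whose half-angle $\theta$ is given by $\sin\theta=e^{t/k}|D\ell|$. At distance $\rho$ from the edge we have $H=k\cot\theta/\rho$, and the normal velocity is $\rho\dot\theta=\rho\tan\theta/k$. So \eqref{flow} holds away from the edge. Since $K\subset C_s(\ell)$, the avoidance principle applies.
\end{proof}

\begin{rem}\label{R:close}
Let $P\subset\R^j$ be closed and convex, and let $e^{t/k}|D\ell_0|\le\frac14$. Suppose that a set $K$ lies in $C_t(\ell_0+m)$ for every affine function $m$, nonnegative on $P$, for which this set is defined. Then
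\begin{equation}\label{close}
|y|\le2e^{t/k}\ell_0(z)\quad\text{and}\quad\dist(z,P)\le2e^{t/k}\ell_0(z)\qquad\forall\,(z,y)\in K.
\end{equation}
The first estimate follows by taking $m=0$. For the second, let $z\notin P$, choose $m$ with $|Dm|=\frac12e^{-t/k}$ and $m(z)=-|Dm|\dist(z,P)$, and use $\ell_0(z)+m(z)\ge0$. If $P$ is compact, \eqref{close} confines $K$ to a bounded set.
\end{rem}

\begin{lem}\label{L:core}
Let $K_t$ be an ancient orbit. Then:
\begin{enumerate}
\item[(i)] $P$ is non-empty and $\dim P\le n-1$.
\item[(ii)] Every closed half-space containing $P$ is a limit of half-spaces each of which contains some $K_s$.
\item[(iii)] Every $K_t$ is symmetric with respect to all hyperplanes containing $P$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $C=\bigcap_s\rec K_s$ and $L=C\cap(-C)$. All $K_s$ are invariant under translations in $L$, and $L\ne\R^{n+1}$. The cone $C\cap L^\perp$ contains no line, so
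\[
E=\{e\in L^\perp:\ v\cdot e<0\text{ for all }0\ne v\in C\cap L^\perp\}
\]
is non-empty and open in $L^\perp$. We claim that for $e\in E$
\begin{equation}\label{half}
P\subset\{x\cdot e<\lambda\}\quad\Longrightarrow\quad K_s\subset\{x\cdot e<\lambda\}\ \text{ for some }s.
\end{equation}
Otherwise there are $s_i\to-\infty$ and $x_i\in K_{s_i}\cap L^\perp$ with $x_i\cdot e\ge\lambda$. A bounded subsequence would accumulate at a point of $P$. An unbounded one would produce a unit vector $v\in C\cap L^\perp$ with $v\cdot e\ge0$. Both are impossible. The second argument also shows that $x\cdot e$ is bounded above on $P$.

(i) Suppose that $P$ is empty. By \eqref{half} and Lemma \ref{L:refl}, $K_t$ has the property \eqref{refl} for every unit vector $e\in E$ and \emph{every} $\lambda\in\R$. This means that $-e\in\rec K_t$. Hence $C$ contains the open set $L-E$, and therefore a ball $B_c(v)$ with $|v|=1$.

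For $p\in K_s$ we then have $B_{cR}(p+Rv)\subset K_s$ for all $R>0$. Fix $\tau$ with $ce^{\tau/n}>1$ and let $R\to\infty$. It follows that $K_{s+\tau}=\R^{n+1}$ for every $s$, a contradiction.

If $P$ contained an $n$-dimensional convex set, the areas $|\partial(K_s\cap\bar B_R)|$ would be bounded below by a positive constant for some fixed $R$. Letting $s\to-\infty$ in Corollary \ref{C:osc} would give $K_t=\R^{n+1}$ for every $t$.

(ii) Let $P\subset\{x\cdot e\le\lambda\}$. Then $e\in L^\perp$ and $v\cdot e\le0$ on $C$. Choose $e_0\in E$ and $\lambda_0>\sup_Px\cdot e_0$. For $\delta>0$ we have $e+\delta e_0\in E$, and \eqref{half} applies to this vector with $\lambda+\delta\lambda_0$ in place of $\lambda$.

(iii) By (ii) and Lemma \ref{L:refl}, $K_t$ has the property \eqref{refl} for every half-space containing $P$. Use this for both sides of a hyperplane containing $P$.
\end{proof}

\section{$C^2$-estimates and uniqueness}
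We call a convex domain \emph{tame} if, for some splitting with $k\ge1$, it lies in a set $\{|y|\le\ell(z)\}$ with $\ell$ affine. A closed convex set without lines lies in a round cone. Hence $K$ is tame unless, after a rotation,
\begin{equation}\label{wild}
K=K^0\times\R^{n-1}\quad\text{with }K^0\subset\R^2\text{ unbounded}.
\end{equation}

\begin{lem}\label{L:curv}
Let $X_t$, $a\le t\le b$, be a flow of ovals.
\begin{enumerate}
\item[(i)] If $b-a\le1$ and $X_b\subset\{|y|\le\ell(z)\}$, where $k\ge1$ and $|D\ell|\le\Lambda$, then
\[
q\le c(\Lambda)(t-a)^{-1/2}\ell(z).
\]
\item[(ii)] If $X_a\cap\bar B_r(x_0)=\emptyset$, then $H\le c(n)/r$ in $B_{r/2}(x_0)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We have $\ell>0$ on the ovals. The function $\eta=2\ell-|y|^2/\ell$ is concave and satisfies $\ell\le\eta\le2\ell$ and $|D\eta|\le2+3\Lambda$ there. Its second derivative in any unit $y$-direction is $-2/\ell$. Since $k+1\ge2$, every tangent hyperplane contains such a direction, so $\tr_{TM}D^2\eta\le-2/\ell$.

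At a maximum of $(t-a)^{1/2}q/\eta$ the gradient terms cancel, and \eqref{evol} gives
\[
0\le\frac1{2(t-a)}+1+c\,\frac q\eta-\frac{2q^2}{\ell\eta}.
\]
This bounds the maximum.

(ii) Let $\zeta=r^2-|x-x_0|^2$. At a positive maximum of $H\zeta$, which occurs for $t>a$, \eqref{evol} gives
\[
0\le-\frac1n+\frac{4rq+2nq^2}\zeta.
\]
If $q\le r$, then $H\zeta\le(4n+2n^2)r$. If $q>r$, then $H\zeta\le r$.
\end{proof}

The next lemma replaces the comparison principle at infinity.

\begin{lem}\label{L:contact}
Let $X_t$ be a flow of ovals, $K'_t$ a convex solution, and $Z=Z(t,x)$ a positive function. Suppose that
\[
f=\dist(x,X_t)-Z(t,x)\le0\qquad\text{on }K_t'
\]
for $t\le t_1$ near $t_1$, with equality at $(t_1,x)$, $x\in K'_{t_1}$, and that $Z$ is smooth near this point. Let $q$ be the speed of $\partial X_{t_1}$ at the point nearest to $x$, and put $Q=q+Z$. There are constants $\e_0(n)>0$ and $c(n)$ such that, at $(t_1,x)$,
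\begin{equation}\label{contact}
|DZ|+Q|D^2Z|\le\e_0\quad\Longrightarrow\quad
\partial_tZ\le Z+c\bigl(Q|DZ|+Q^2|D^2Z|\bigr).
\end{equation}
\end{lem}
\begin{proof}
The function $d=\dist(\cdot,X_t)$ is smooth near $(t_1,x)$, where $d=Z>0$. Let $\nu$ be the normal and $\kappa_i$ the principal curvatures at the nearest point. Then $Dd=\nu$, $\partial_td=-q$, $D^2d\ge0$, $D^2d\,\nu=0$, and
\[
\tr D^2d=\sum_i\frac{\kappa_i}{1+d\kappa_i}\ge\frac H{1+dH}=\frac1Q.
\]
Since $Df=\nu-DZ\ne0$, the point $x$ lies on $M'=\partial K'_{t_1}$. Moreover $Df=\mu\nu'$, where $\nu'$ is the outer normal of $M'$ and $\frac12\le\mu\le1+|DZ|$. In particular $D^2d(\nu',\nu')\le4|DZ|^2\tr D^2d$.

From $\Delta_{M'}f\le0$ we deduce
\[
\mu H'\ge\tr_{TM'}D^2f\ge Q^{-1}\bigl(1-4|DZ|^2-nQ|D^2Z|\bigr).
\]
Differentiating $f$ along the trajectory of $\partial K'_t$ through $x$ we get
\[
0\le-q-\partial_tZ+\frac\mu{H'}\le-q-\partial_tZ+Q\bigl(1+c|DZ|+cQ|D^2Z|\bigr),
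\]
which is the assertion.
\end{proof}

Theorem \ref{T2} is a consequence of the following more precise statement.

\begin{thm}\label{T:cauchy}
Let $K'_t$, $0<t<T'$, be a convex solution which converges to a convex domain $K'_0$ as $t\downarrow0$. Then $K'_t=\Phi_tK'_0$. Moreover, if a convex domain $K$ is not tame, then $\Phi_tK=\R^{n+1}$ for all $t>0$.
\end{thm}
\begin{proof}
The avoidance principle gives $\Phi_tK_0'\subset K'_t$. Fix $b<T'$, and assume for the moment that $K'_b$ is tame. Let $0<\delta<\min(1,b)$. By Lemma \ref{L:curv}(i), the flows $X_t$ of all ovals in the interior of $K'_0$ satisfy
\begin{equation}\label{qdelta}
q\le c_\delta\jx\qquad\text{for }\delta\le t\le b.
\end{equation}
We claim that
\begin{equation}\label{shift}
K'_t\subset\Phi_{t+\delta}K'_0\qquad\forall\,0\le t\le b-\delta.
\end{equation}
The inclusion holds at $t=0$ and passes to increasing limits of times. It therefore suffices to extend it beyond a time $a<b-\delta$ at which it holds.

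Let $0<\eta<1$. There is $a'\in(a,b-\delta)$ such that
\begin{equation}\label{right}
\dist(x,K'_a)\le\eta\jx\qquad\forall\,x\in K'_{a'}.
\end{equation}
Otherwise there are $t_i\downarrow a$ and $x_i\in K'_{t_i}$ violating this inequality. Since $K'_a=\bigcap_{t>a}K'_t$, we have $|x_i|\to\infty$. Any limit of $x_i/|x_i|$ lies in $\rec K'_t$ for all $t>a$, hence in $\rec K'_a$. Along a subsequence we obtain $\dist(x_i,K'_a)=o(|x_i|)$, a contradiction.

For $0<\e<\eta$ and a constant $\Lambda>0$ put
\[
Z=\e e^{\Lambda(t-a)}\jx^2,\qquad f=\dist(x,X_{t+\delta})-Z.
\]
We only use ovals $X$ containing a fixed ball. Then $f<0$ outside some ball $B_R$ which does not depend on $X$. Since \eqref{shift} holds at $t=a$, all sufficiently large $X$ satisfy
\[
\dist(x,X_{a+\delta})<\dist(x,K'_a)+\e\qquad\text{in }\bar B_R.
\]
In particular $f<0$ on $K'_a$ at time $a$.

Suppose that $f$ has a first zero on $K'_t$ at some time $t\le a'$. There $Z\le2\eta\jx$ by \eqref{right}. Using \eqref{qdelta} and enlarging $c_\delta$, we find
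\[
Q\le c_\delta\jx,\qquad|DZ|\le2Z\jx^{-1},\qquad|D^2Z|\le2Z\jx^{-2}.
\]
If $\eta$ is small in terms of $c_\delta$, then \eqref{contact} applies and bounds $\Lambda$ by a constant depending only on $n$ and $c_\delta$. For larger $\Lambda$ there is thus no zero. Letting $X$ exhaust $K'_0$, and then $\e\to0$, we obtain \eqref{shift} on $[a,a']$.

Hence $K'_{t-\delta}\subset\Phi_tK'_0$, and $\delta\to0$ gives $K'_t=\Phi_tK'_0$ for $t\le b$.

It remains to discuss tameness. Let $Y_t\subset\R^2$ be a flow of plane ovals with the origin inside $Y_0$. Then $Y_t\times\R^{n-1}$ is a tame convex solution, so it equals $\Phi_t(Y_0\times\R^{n-1})$ by what we have just proved. The support function of $Y_t$ solves $\partial_th=h_{\theta\theta}+h$. By the positivity of the heat kernel,
\[
\min h(t,\cdot)\ge c(t)\int h(0,\theta)\,d\theta=c(t)|\partial Y_0|,\qquad c(t)>0.
\]
If $K$ has the form \eqref{wild}, we can choose $Y_0\subset K^0$ with arbitrarily large perimeter. Therefore $\Phi_tK=\R^{n+1}$ for $t>0$. Finally, $\Phi_\tau K'_b\subset K'_{b+\tau}\ne\R^{n+1}$ for small $\tau>0$, so $K'_b$ is indeed tame.
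\end{proof}

\begin{rem}\label{R:orbit}
By Theorem \ref{T:cauchy}, every ancient convex solution is the restriction of a unique ancient orbit. The same is true for a family of convex cones which is a convex solution away from the common vertex. Indeed, the avoidance principle still holds, and the first zero of $f$ cannot lie at the vertex, because the vertex belongs to $K'_a$.
\end{rem}

\begin{lem}\label{L:reg}
Let $K_t$ be an ancient orbit, $t<T$, and $x\in\partial K_t\setminus P$. Near $(t,x)$ the boundaries form a smooth solution of \eqref{flow} with $H>0$.
\end{lem}
\begin{proof}
Choose $s<t$ and $r>0$ with $\bar B_r(x)\cap K_s=\emptyset$, and choose $t'\in(t,T)$. The set $K_{t'}$ is tame by Theorem \ref{T:cauchy}. By Lemma \ref{L:curv}, the flows of ovals exhausting $K_s$ satisfy $c^{-1}\le H\le c$ in a fixed neighbourhood of $(t,x)$. Convexity gives $|A|\le H$.

Near $(t,x)$ these flows are therefore graphs with uniform $C^2$-bounds. They solve a uniformly parabolic equation which is concave in the second derivatives. The interior estimates of Krylov \cite{K} and the Schauder estimates show that they converge smoothly.
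\end{proof}

\section{Convergence of the rescaled flow}
Let $K_t$ be an ancient orbit. By Lemma \ref{L:core} we can use the coordinates $(z,y)$ of the introduction, and $K_t$ is invariant under $O(k+1)$. Its slices are balls $\{|y|\le u(t,z)\}$. For $z\in P$ they shrink to a point as $t\to-\infty$. Hence, for all sufficiently negative $t$, $u(t,\cdot)$ is a finite concave function on a convex set containing $P$. We put
\[
\f_t=e^{-t/k}u(t,\cdot).
\]

\begin{lem}\label{L:conv}
As $t\to-\infty$, $\f_t$ converges locally uniformly in $\ri P$ to a positive concave function $\f$. Furthermore, there is an affine function $\ell_0$ such that $K_t$ satisfies \eqref{close} for all sufficiently negative $t$.
\end{lem}
\begin{proof}
Fix $z_0\in\ri P$ and a ball $B^j_{r_0}(z_0)\subset P$. The set $K_s$ contains the convex hull of this ball and the slice at $z_0$. As $s\to-\infty$, these hulls stay in a fixed ball, and their surface area is at least
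\[
c\,u(s,z_0)^k=c\,e^s\f_s(z_0)^k.
\]
Corollary \ref{C:osc}, applied up to a fixed time $t<T$, shows that $\f_s(z_0)$ is bounded above.

Let $\ell_s\ge\f_s$ be an affine function with $\ell_s(z_0)=\f_s(z_0)$. Since $\ell_s\ge0$ on $P$, we have $|D\ell_s|\le\f_s(z_0)/r_0$. Lemma \ref{L:cone} gives
\begin{equation}\label{tangent}
K_t\subset C_t(\ell_s)\qquad\text{for }t\ge s,\quad e^{t/k}|D\ell_s|<1.
\end{equation}
If $\f_s(z_0)$ tended to zero along a sequence, so would $\ell_s$, and $K_t$ would lie in $\{y=0\}$. Thus $\f_s(z_0)$ is also bounded below by a positive constant.

By concavity, every sequence $s_i\to-\infty$ has a subsequence along which $\f_{s_i}$ converges locally uniformly in $\ri P$ to a positive concave function $\psi$. For given $z_0$ we may also assume $\ell_{s_i}\to\ell_0$, where $\ell_0(z_0)=\psi(z_0)$. Then \eqref{tangent} gives $K_t\subset C_t(\ell_0)$, and hence
\[
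\limsup_{t\to-\infty}\f_t(z_0)\le\psi(z_0).
\]
This holds for every subsequential limit $\psi$ and every $z_0$, so all these limits agree.

Finally, let $m$ be affine on $\R^j$ with $m\ge0$ on $P$. By Lemma \ref{L:core}(ii), and since $(z,y)\in K_s$ implies $(z,0)\in K_s$, $m$ is a limit of affine functions $m_\delta$ on $\R^j$ each of which is nonnegative on $K_s$ for all sufficiently negative $s$. For such $s$,
\[
K_s\subset\{|y|\le e^{s/k}(\ell_s+m_\delta)(z)\}.
\]
Apply Lemma \ref{L:cone}, let $s=s_i\to-\infty$, and then let $m_\delta\to m$. We obtain $K_t\subset C_t(\ell_0+m)$ whenever this set is defined. Now use Remark \ref{R:close}.
\end{proof}

We call $(P,\f)$ the \emph{datum of the orbit}. With it we associate the convex domains
\[
D=\overline{\{(z,y):z\in\ri P,\ |y|<\f(z)\}},\qquad
D_t=\{(z,y):(z,e^{t/k}y)\in K_t\}.
\]

\begin{cor}\label{C:conv}
The sets $D_t$ converge to $D$ as $t\to-\infty$. If $P$ is compact, then all $K_t$ are compact and
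\begin{equation}\label{area}
|\partial K_t|=e^t|\Ss^k|\int_P\f^k\,dz.
\end{equation}
\end{cor}
\begin{proof}
A subsequential limit of the $D_t$ is closed and convex. It lies in $P\times\R^{k+1}$ by \eqref{close}, and it has the same slices as $D$ over $\ri P$. Hence it equals $D$.

If $P$ is compact, then $K_t$ is compact for very negative $t$ by \eqref{close}, and thus for all $t$. The quantity
\begin{equation}\label{areaD}
e^{-t}|\partial K_t|=\int_{\partial D_t}\sqrt{|\nu_y|^2+e^{2t/k}|\nu_z|^2}
\end{equation}
does not depend on $t$. By the weak continuity of the surface area measure it converges to $\int_{\partial D}|\nu_y|=|\Ss^k|\int_P\f^k$.
\end{proof}

\section{Classification}
We first classify the ancient orbits, and then decide which of them are smooth.

\begin{thm}\label{T:orbit}
Every datum $(P,\f)$ is the datum of exactly one ancient orbit $K_t$. For every affine function $\ell\ge\f$ there holds
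\begin{equation}\label{major}
K_t\subset C_t(\ell)\qquad\text{as long as }e^{t/k}|D\ell|<1.
\end{equation}
\end{thm}

The proof is divided into three lemmata.

\begin{lem}\label{L:comp}
Let $K_t$ and $K'_t$ be ancient orbits with data $(P,\f)$ and $(P',\f')$. Suppose that $P\subset P'$ have the same dimension, that $\f\le\f'$ on $\ri P$, and that $P$ is compact. Then $K_t\subset K'_t$ for all $t$.
\end{lem}
\begin{proof}
Place the origin in $\ri P$. For $\e>0$ the compact set $D$ lies in the interior of $(1+\e)D'$. By Corollary \ref{C:conv} we have $K_s\subset(1+\e)K'_s$ for all sufficiently negative $s$. The inclusion is preserved by $\Phi_t$, and we let $\e\to0$.
\end{proof}

\begin{lem}\label{L:exist}
Every datum belongs to an ancient orbit which satisfies \eqref{major} and is contained in every ancient orbit with the same datum.
\end{lem}
\begin{proof}
First let $P$ be compact. Define
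\[
E_s=\{(z,e^{s/k}y):(z,y)\in D\},\qquad K^s_t=\Phi_{t-s}E_s.
\]
By Lemma \ref{L:cone} the sets $K^s_t$ satisfy \eqref{major}. Fix an affine function $\ell_0\ge\f$. By Remark \ref{R:close} they also satisfy \eqref{close} for $s\le t\le t_0$, where $t_0$ is independent of $s$, and so they are uniformly bounded for these times. The computation \eqref{areaD}, applied to $E_s$, shows that
\[
\lim_{s\to-\infty}|\partial K^s_t|=e^t|\Ss^k|\int_P\f^k.
\]

Choose $s_i\to-\infty$ such that $K^{s_i}_t$ converges for every $t\in t_0-\mathbb N$. The limits contain $P$, are invariant under $O(k+1)$, and have positive surface area. Since $j\le n-1$, they are not contained in $\{y=0\}$, and hence they are convex domains. By the continuity of $\Phi_t$ they belong to one ancient orbit $K_t$.

This orbit satisfies \eqref{major} and \eqref{close}, so its datum is $(P,\f')$ with $\f'\le\f$. By \eqref{area} we have $\int_P\f'^k=\int_P\f^k$, and thus $\f'=\f$. Minimality follows from Lemma \ref{L:comp}.

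Now let $P$ be unbounded, with $0\in\ri P$. Let $K^i_t$ be the orbit just constructed for $P\cap\bar B_i(0)$ and the restriction of $\f$. These orbits increase with $i$ by Lemma \ref{L:comp}. The closure $K_t$ of their union satisfies $K_t=\Phi_{t-s}K_s$, as well as \eqref{major} and hence \eqref{close}. Therefore it is an ancient orbit with datum $(P,\f)$. Minimality again follows from Lemma \ref{L:comp}.
\end{proof}

For compact $P$, uniqueness is contained in Lemma \ref{L:comp}. In general, the dilation argument orders two orbits only in bounded regions, and we have to exclude an influence from infinity.

\begin{lem}\label{L:unique}
Two ancient orbits with the same datum coincide.
\end{lem}
\begin{proof}
Let $K_t$ be the orbit of Lemma \ref{L:exist}, and let $K'_t\supset K_t$ be another one with the same datum. Place the origin in $\ri P$, and put
\[
\tilde K_t=(1+\e)K_t,\quad 0<\e<1,\qquad\sigma=\sigma(t)=e^{t/k}.
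\]
It suffices to prove $K'_t\subset\tilde K_t$ for $t\le t_1$, with $t_1$ independent of $\e$. The constants $c$ below depend only on the two orbits.

By Lemma \ref{L:conv} and Lemma \ref{L:curv}(i) there is $t_0<0$ such that for $t\le t_0$
\begin{equation}\label{apriori}
\dist(x,P)\le c\,\sigma\jx\quad\text{on }K'_t,\qquad q\le c\,\sigma\jx\quad\text{on }\partial X_t.
\end{equation}
Here $X_t$ is any flow of ovals contained in $\tilde K_t$ which starts no later than $t-1$. For $\Lambda>0$ define
\[
G=\sigma^{-1}(\Lambda-\log\jx)_+^2,\qquad Z=\jx e^{-G}.
\]
We shall show that, if $t_1\le t_0$ is sufficiently negative, independently of $\e$ and $\Lambda$, then
\begin{equation}\label{gauss}
\dist(x,\tilde K_t)\le Z(t,x)\qquad\forall\,x\in K'_t,\ t\le t_1.
\end{equation}
The lemma then follows by letting $\Lambda\to\infty$.

The set $D$ lies in the interior of $(1+\e)D$. By Corollary \ref{C:conv} we have
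\[
K'_s\cap\{\log\jx\le\Lambda\}\subset\tilde K_s
\]
for all sufficiently negative $s$. Where $\log\jx>\Lambda$ we have $Z=\jx$. In view of \eqref{apriori} and $P\subset\tilde K_s$, it follows that $\dist(x,\tilde K_s)<Z(s,x)$ on all of $K'_s$.

Fix such an $s<t_1$. Let $X'_t$, $s\le t\le t_1$, be a flow of ovals starting at time $s$ in the interior of $K'_s$. It stays in a bounded set. Let $X_t$ be a flow of ovals starting at time $s-1$ in the interior of $\tilde K_{s-1}$. If its initial oval is sufficiently large, then
\[
\dist(x,X_s)<Z(s,x)\ \text{ on }X'_s,\qquad
\dist(x,X_t)\le\dist(x,X_s)\le c\,\sigma(t)\jx\ \text{ on }X'_t.
\]

Suppose that $\dist(x,X_t)-Z$ has a first zero on $X'_t$ at some time $t\le t_1$. At this point
\begin{equation}\label{Glarge}
e^{-G}\le c\,\sigma,\qquad Q\le c\,\sigma\jx.
\end{equation}
So $G$ is as large as we please if $t_1$ is sufficiently negative. In particular $G\ge1$, and $Z$ is smooth near the point. Differentiation gives
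\[
\partial_tZ=\frac GkZ,\qquad|DZ|\le c\sqrt{\frac G\sigma}\,\frac Z{\jx},\qquad|D^2Z|\le c\,\frac G\sigma\,\frac Z{\jx^2}.
\]
Together with \eqref{Glarge} this yields
\[
|DZ|\le c\,(Ge^{-G})^{1/2},\qquad Q|D^2Z|\le c\,Ge^{-G},
\]
and both bounds are small. Hence \eqref{contact} applies, and we obtain
\[
\frac Gk\le1+c\sqrt{\sigma G}+c\,\sigma G.
\]
This is impossible for small $\sigma$ and large $G$.

Therefore $\dist(x,\tilde K_t)\le\dist(x,X_t)<Z$ on $X'_t$. Letting $X'_s$ exhaust $K'_s$, and then $s\to-\infty$, we arrive at \eqref{gauss}.
\end{proof}

This completes the proof of Theorem \ref{T:orbit}.

\begin{lem}\label{L:smooth}
Let $K_t$ be the ancient orbit with datum $(P,\f)$, and let $z_1\in\partial P$. If the limit in \eqref{slope} holds at $z_1$, then $(z_1,0)$ is an interior point of every $K_t$. Otherwise it is a singular point of $\partial K_t$ for all sufficiently negative $t$.
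\end{lem}
\begin{proof}
Suppose that the limit holds. Let $K^*_t$ be the orbit with datum $(\bar B^j_1(0),1)$. Comparison with expanding balls shows that $K^*_t$ exhausts $\R^{n+1}$ as $t\to\infty$. The orbit with constant datum $(\bar B^j_\rho(z),a)$ is
\begin{equation}\label{model}
(z,0)+\rho K^*_{t+k\log(a/\rho)}.
\end{equation}

Choose a ball $B^j_{r_0}(z_0)\subset P$, and for small $r>0$ put
\[
z=z_1+r(z_0-z_1),\qquad\rho=\tfrac12rr_0,\qquad a=\tfrac12\f(z).
\]
Then $B^j_{2\rho}(z)\subset P$, and $\f\ge a$ on $\bar B^j_\rho(z)$ by concavity. By Lemma \ref{L:comp}, $K_t$ contains the set \eqref{model}. As $r\to0$, the ratio $|z-z_1|/\rho$ stays constant, while
\[
\frac a\rho\ge\frac{\f(z)}{\dist(z,\partial P)}\to\infty.
\]
Hence $(z_1,0)$ lies in the interior of $K_t$.

If the limit fails, there are $z_i\to z_1$ in $\ri P$ with $\f(z_i)\le c\dist(z_i,\partial P)$. Affine functions $\ell_i\ge\f$ with $\ell_i(z_i)=\f(z_i)$ then satisfy $|D\ell_i|\le c$. A subsequence converges to an affine function $\ell\ge\f$ with $\ell(z_1)=0$. By \eqref{major}, for very negative $t$ the set $K_t$ lies in a cone whose edge contains $(z_1,0)\in K_t$. So $\partial K_t$ is not $C^1$ at this point.
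\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
An ancient convex solution is the restriction of an ancient orbit, by Remark \ref{R:orbit}. Lemma \ref{L:core} and Lemma \ref{L:conv} give the assertions on $P$, the symmetry and \eqref{lim}. Lemma \ref{L:smooth} gives \eqref{slope}.

Conversely, let $(P,\f)$ satisfy \eqref{slope}, and let $K_t$ be the orbit of Theorem \ref{T:orbit}. The points of $\ri P$ are interior points of every $K_t$, since $u>0$ there. The same holds for the points of $\partial P$ by Lemma \ref{L:smooth}. Hence Lemma \ref{L:reg} shows that $K_t$, $t<T$, is a convex solution. Every ancient convex solution with this datum is a restriction of it, by Remark \ref{R:orbit} and Theorem \ref{T:orbit}. The last assertion follows from Corollary \ref{C:conv}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The self-expanders with constant $c$ are the leaves at $t=0$ of the ancient convex solutions satisfying $K_{t+\tau}=e^{c\tau}K_t$. The two sides of this equation are ancient orbits with data
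\[
(P,\,e^{\tau/k}\f)\qquad\text{and}\qquad\bigl(e^{c\tau}P,\ e^{c\tau}\f(e^{-c\tau}\,\cdot\,)\bigr).
\]
By Theorem \ref{T:orbit} they agree for all $\tau$ if and only if $P$ is a cone with vertex $0$ and $\f$ is homogeneous of degree $d=1-\frac1{kc}$. A positive concave function cannot decrease along a ray, so $d\ge0$; for $j=0$ we have $d=0$.

If $n=2$, then $k\ge1$ and $j\le1$, so the surface is invariant under the rotations about an axis. If $n\ge3$, take the quadrant $P=[0,\infty)^2$ and $\f=z_1^\alpha z_2^\beta$, where $\alpha,\beta>0$ and $\alpha+\beta<1$. This datum satisfies \eqref{slope}. The recession cone of the corresponding expander is $P$, so the expander is not a hypersurface of revolution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Convex hypersurfaces of $\Ss^n$ move by inverse mean curvature if and only if the cones over them solve \eqref{flow} away from the vertex. By Remark \ref{R:orbit}, an ancient solution in $\Ss^n$ thus defines an ancient orbit which is invariant under dilations. By Theorem \ref{T:orbit}, an orbit has this invariance if and only if $P$ is a cone with vertex $0$ and $\f$ is homogeneous of degree $1$. This excludes $P=\{0\}$. By Lemma \ref{L:reg} and Lemma \ref{L:smooth}, the cones are smooth away from the vertex for all $t<T$ if and only if the limit in \eqref{slope} holds on $\partial P\setminus\{0\}$.
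\end{proof}

\end{document}
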